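\documentclass[11pt,a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[top=3cm,bottom=3cm,left=2.5cm,right=2.5cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem*{remarks*}{Remarks}
\newtheorem*{example*}{Example}
\newtheorem*{definition*}{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Hk}{\mathcal{H}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pres}{r}

\keywords{Jacquet modules, stabilisation, cuspidal representations, intertwining operators}
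\subjclass[2020]{Primary 22E50; Secondary 22E35, 20E42, 11F70.}

\begin{document}

\begin{abstract}
We prove, for every reductive group over a nonarchimedean local field, that Bernstein's stabilisation theorem holds with a bound that is linear in the level and independent of the field. The conjectures of Finis, Lapid and M\"uller on the supports of cuspidal matrix coefficients and on the degrees of intertwining operators follow, in every residue characteristic.
\end{abstract}

\title{Effective stabilisation for reductive groups over local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A vector in a smooth representation of a reductive $p$-adic group dies in a Jacquet module exactly when its average over some compact subgroup of the unipotent radical is zero. Bernstein's stabilisation theorem \cite{Bernstein} says that one subgroup will do for all vectors of a given congruence level $n$, in all representations at once. In this paper we determine how large that subgroup has to be. Our main result is that its radius, measured in the Bruhat--Tits building, can be taken to be linear in $n$.

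The qualitative theory is well developed. Stabilisation underlies the second adjoint theorem \cite{Bernstein,Bushnell}, which is now known with coefficients in $\Z[1/p]$ by work of Dat \cite{Dat} and of Dat, Helm, Kurinczuk and Moss \cite{DHKM}. The bound provided by Bernstein's proof, however, is the largest dimension of the space of vectors of level $n$ in an irreducible representation, and this grows exponentially with $n$.

Linear bounds are needed in applications of the trace formula. With these in view, Finis, Lapid and M\"uller \cite{FLM} conjectured that cuspidal matrix coefficients of level $n$ are supported in a ball of radius $O(n)$ modulo the centre; that the matrix coefficients of level $n$ of the standard intertwining operators are rational functions of degree $O(n)$; and that the latter bound is uniform over the places of a number field. They proved this for $\mathrm{GL}_N$, and Lapid \cite{Lapid} gave another proof of the support bound for that group. For other groups the known approach \cite{FLM,FL} requires the cuspidal representations to be compactly induced. By \cite{BK,Stevens,Fintzen} it applies, for example, to classical groups when $p\neq2$, and to tame groups when $p$ does not divide the order of the Weyl group. To our knowledge the conjectures have remained open in general. We prove them for all groups and all $p$, without using any construction of cuspidal representations.

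The method is suggested by the work of Crisp, Meir and Onn on general linear groups over finite rings \cite{CMO2}, which builds on \cite{CMO1,Dat}. They replace the averaging operator $e_U$ by the product $e_Ue_V$ of the averages over two opposite unipotent subgroups, and they control this product by regarding its factors as orthogonal projections. We do the same with subgroups that are too large to lie in a common compact group. A product of two orthogonal projections vanishes as soon as its trace does, and traces can be compared through the Plancherel formula. This lets us deduce the cuspidal case from the case of induced representations, which we treat one Bruhat cell at a time.

\subsection*{Notation and definitions.}
Let $F$ be a nonarchimedean local field, of any characteristic, with uniformiser $\varpi$ and residue characteristic $p$. Let $G$ be the group of $F$-points of a connected reductive group, $S$ a maximal split torus, and $W$ the relative Weyl group. Fix a $W$-invariant inner product on $X_*(S)\otimes\R$ for which all roots have norm at most $1$. It defines a metric $d$ on the extended building $\B$ of $G$, and on the building $\B(M)\subseteq\B$ of each Levi subgroup $M$.

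A \emph{constant} is a positive number that depends only on the absolute root datum of $G$ with its Galois action, on the Tits index, and on the inner product. The notation $O(\cdot)$ refers to constants in this sense. Thus constants do not depend on $F$ or on $p$.

For $x\in\B$ let $G_x$ be the stabiliser of $x$, and for real $n\geq1$ let $G_{x,n}$ be the Moy--Prasad subgroup; see \cite[Chapter 13]{KP}. This is an open normal pro-$p$ subgroup of $G_x$, and
\begin{equation}\label{eq:MP}
gG_{x,n}g^{-1}=G_{gx,n},\qquad G_{y,n+d(x,y)}\subseteq G_{x,n}.
\end{equation}
When $x$ is understood we write $|g|=d(x,gx)$, and we say that a vector has \emph{level $n$} if it is fixed by $G_{x,n}$. For a closed pro-$p$ subgroup $H$, the operator of averaging over $H$ is denoted by $e_H$.

Let $P=MU$ and $\overline P=MV$ be opposite proper parabolic subgroups, and let $x\in\B(M)$. The group $K=G_{x,n}$ is the product, in any order, of its intersections $K_U$, $K_M$ and $K_V$ with $U$, $M$ and $V$, and we have $K_M=M_{x,n}$. If $y$ and $y'$ lie in an apartment of $\B(M)$, the description of these groups by affine roots gives
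\begin{equation}\label{eq:roots}
U\cap G_y\subseteq G_{y',n}\qquad\text{whenever $a(y'-y)\geq n$ for all roots $a$ of $U$.}
\end{equation}

Let $\lambda=\lambda_P$ be the sum of the absolute coroots belonging to $U$. This is an $F$-rational central cocharacter of $M$, and $a(\lambda)\geq1$ for every root $a$ of $U$. The element $t=\lambda(\varpi)$ translates $\B(M)$ by $-\lambda$. For real $k\geq0$ put
\[
U_k=U\cap G_{x+k\lambda},\qquad V_k=V\cap G_{x-k\lambda}.
\]
These pro-$p$ groups increase with $k$, and they exhaust $U$ and $V$. The Jacquet module $X_U$ of a smooth $\Z[1/p][G]$-module $X$ is its module of $U$-coinvariants.

\begin{definition*}
The \emph{$k$th restriction} of $X$ is the $(M\cap G_x)$-module $\pres_kX=e_{U_k}e_{V_0}X$.
\end{definition*}

\begin{example*}
Let $G=\mathrm{GL}_N(F)$, let $P$ be the standard Borel subgroup, and let $G_x=\mathrm{GL}_N(\mathfrak o)$, where $\mathfrak o$ is the ring of integers. Then $\pres_0$ makes sense for representations of $\mathrm{GL}_N(\mathfrak o/\varpi^n)$, and it is the restriction functor of \cite{CMO2}. For $n=1$ the operator $e_{U_0}$ is injective on $V_0$-fixed vectors, by a theorem of Howlett and Lehrer \cite{HL}. For $n\geq2$ it has a kernel. In general further vectors may be lost as $k$ increases, and the problem is to say when this stops.
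\end{example*}

\begin{example*}
Suppose that $v\neq0$ has level $n$ and dies in $X_U$. For each integer $j\geq n$ the vector $t^{-j}v$ has level $n+j|\lambda|$ and dies in $X_U$. By \eqref{eq:roots} it is fixed by $U_{j-n}$, so it is not killed by $e_{U_{j-n}}$. The linear growth in Theorem \ref{thm:main}(a) below is therefore best possible.
\end{example*}

\section{Main results}

We begin with the effective form of the stabilisation theorem.

\begin{theorem}\label{thm:main}
There is a constant $C$ such that the following hold for every proper parabolic subgroup $P=MU$, every $x\in\B(M)$, all $n\geq1$ and $k\geq Cn$, and every smooth $\Z[1/p][G]$-module $X$.
\begin{enumerate}[\rm(a)]
\item A vector $v\in X$ of level $n$ dies in $X_U$ if and only if $e_{U_k}v=0$.
\item The quotient map $X\to X_U$ restricts to an isomorphism $(\pres_kX)^{M_{x,n}}\cong(X_U)^{M_{x,n}}$.
\end{enumerate}
\end{theorem}

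Call $X$ \emph{cuspidal} if all of its proper Jacquet modules vanish, and write $\overline d$ for distance in the reduced building. Theorem \ref{thm:main} implies the support conjecture of \cite{FLM}, along with its analogue for modular and integral representations.

\begin{corollary}\label{cor:support}
There is a constant $C$ such that for all $x\in\B$, $n\geq1$ and $g\in G$ with $\overline d(x,gx)>Cn$, the operator $e_{G_{x,n}}\,g\,e_{G_{x,n}}$ is zero on every cuspidal smooth $\Z[1/p][G]$-module.
\end{corollary}

To state the last result, recall that a Levi subgroup $L$ acts on the Euclidean factor of $\B(L)$ through a lattice $\Lambda_L$ of translations. The characters of $\Lambda_L$ are the unramified characters of $L$. A \emph{Laurent polynomial of radius $r$} is a linear combination of the functions $\chi\mapsto\chi(\nu)$ with $\nu\in\Lambda_L$ and $|\nu|\leq r$.

Let $\sigma$ be an irreducible complex representation of $M$, and let $x\in\B(M)$ be special for $G$. Then $G=PG_x$, so restriction to $G_x$ realises all of the normalised induced representations $\Ind_P^G(\sigma\chi)$ on a single space, and similarly for $\overline P$. The standard intertwining operator
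\[
J_\chi:\Ind_P^G(\sigma\chi)\to\Ind_{\overline P}^G(\sigma\chi),\qquad J_\chi f(g)=\int_Vf(\bar ug)\,d\bar u,
\]
converges absolutely for $\chi$ in a nonempty open set, and extends rationally in $\chi$ \cite[IV.1]{Waldspurger}.

\begin{corollary}\label{cor:degree}
For each such $\sigma$ there is a nonzero Laurent polynomial $\beta$ of radius $O(1)$ such that, for every $n\geq1$, the restriction of $\beta(\chi)J_\chi$ to the vectors of level $n$ is a matrix of Laurent polynomials of radius $O(n)$. The constants do not depend on $\sigma$.
\end{corollary}

\begin{remarks*}\quad
\begin{enumerate}[$\square$]
\item For maximal $P$, Corollary \ref{cor:degree} is the local degree conjecture of \cite{FLM}. (Levels and radii are measured there in a faithful representation of $G$, which affects only the constants.) The localisations of a group over a number field have finitely many Galois actions and Tits indices, so the conjectured uniformity in the place follows too. This is the local input required in the work on limit multiplicities in \cite{FLM2,FL}.
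\item It is shown in \cite{FLM}, in characteristic zero, that the support bound for the proper Levi subgroups implies the degree bound for $G$. What was missing for an induction is a way to get from the proper Levi subgroups to the cuspidal representations of $G$ itself. This is supplied by Proposition \ref{prop:cuspidal}.
\item We use the second adjoint theorem only in Lemma \ref{lem:complex}. For complex representations it is not needed for Theorem \ref{thm:main}(a) or for the corollaries.
\end{enumerate}
\end{remarks*}

\section{Proofs}

We start by passing to complex coefficients. Given $P$, $x$ and $n$, put $K=G_{x,n}$ and give $K$ volume $1$. For each integer $k\geq0$ let
\[
U^{(k)}=t^{-k}K_Ut^k,\qquad T=e_Kte_K,\qquad T^*=e_Kt^{-1}e_K.
\]
Conjugation by $t$ shrinks $K_U$, fixes $K_M$ and enlarges $K_V$, so
\begin{equation}\label{eq:T}
T^k=e_Kt^ke_K=t^ke_{U^{(k)}}e_K.
\end{equation}
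We have $U^{(k)}\subseteq U_k$, and \eqref{eq:roots} gives $U_{k-n}\subseteq U^{(k)}$ for $k\geq n$. In particular, a vector of $X^K$ dies in $X_U$ if and only if it is killed by a power of $T$. The map $X^K\to X_U$ intertwines $T$ with $t$.

\begin{lemma}\label{lem:complex}
Theorem \ref{thm:main} follows from its part {\rm(a)} for complex representations.
\end{lemma}

\begin{proof}
Let $C$ be a constant for the complex case of (a), and put $k_0=\lceil(C+1)n\rceil$. For a smooth module $X$, let $I(X)$ be the image of $X^K$ in $(X_U)^{K_M}$. We have $tI(X)\subseteq I(X)$, and
\begin{equation}\label{eq:union}
(X_U)^{K_M}=\bigcup_{j\geq0}t^{-j}I(X).
\end{equation}
Indeed, each element of the left side lifts to some $v\in X^{K_M}$. For large $j$ the vector $t^jv$ is fixed by $K_V$, and it then has the same image as $e_{K_U}t^jv\in X^K$.

Take $X=\Hk=C_c^\infty(G,\Z[1/p])$, with $G$ acting on the left. Under right translation, the module $(\Hk_U)^{K_M}\cong C_c^\infty(K_MU\backslash G,\Z[1/p])$ is parabolically induced from the finitely generated module $C_c^\infty(K_M\backslash M,\Z[1/p])$. By the second adjoint theorem of \cite{DHKM}, parabolic induction over $\Z[1/p]$ has a twist of the opposite Jacquet functor as its right adjoint. This adjoint commutes with directed unions, so induction preserves finite generation. Hence the increasing union \eqref{eq:union} of right $G$-submodules is stationary, which means that $I(\Hk)=(\Hk_U)^{K_M}$.

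Choose $h\in e_K\Hk$ whose image is $t^{-1}$ times the image of $e_K$. Replacing $h$ by $he_K$, we may suppose that $h\in e_K\Hk e_K$. Then $e_K-Th$ dies in $\Hk_U$. Since $\Hk$ embeds in $\Hk\otimes\C$, the complex case of (a) shows that $T^{k_0}$ kills $e_K-Th$. The same argument applies to $\overline P$ and $T^*$, and we transport its conclusion by the anti-involution $g\mapsto g^{-1}$. We obtain $h,h'\in e_K\Hk e_K$ with
\[
T^{k_0}=T^{k_0+1}h=h'T^{k_0+1}.
\]

Now let $X$ be arbitrary and let $k\geq k_0$. We have $T^{k_0}=(h')^jT^{k_0+j}$ for all $j$, so a vector of $X^K$ that dies in $X_U$ is killed by $T^{k_0}$, and therefore by $e_{U_k}$. This proves (a), the converse being obvious. The equality $T^{k_0}X^K=T^{k_0+1}X^K$ gives $I(X)=tI(X)$, and so $I(X)=(X_U)^{K_M}$ by \eqref{eq:union}.

Finally, $(\pres_kX)^{K_M}=e_{U_k}X^{V_0K_M}$. This is contained in $e_{U_k}X^K$, which injects into $X_U$ by (a). It maps onto $(X_U)^{K_M}$ because $X^{V_0K_M}$ contains $t^jX^K$ for large $j$. This proves (b).
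\end{proof}

\textbf{Until the end of the proof of Theorem \ref{thm:main}, all representations are complex.}

We shall need some geometry. For a proper parabolic subgroup $Q$ let $\xi_Q\in\partial\B$ be the point at infinity in the direction $\lambda_Q$; its stabiliser is $Q$. Put $\xi=\xi_P$. We write $\angle_y$ for the angle at a point $y\in\B$, and $\angle=\sup_y\angle_y$ for the angular metric on $\partial\B$. On the boundary of an apartment, $\angle$ is the Euclidean angle.

\begin{proposition}\label{prop:geometry}
Let $x\in\B(M)$, and let $Q=LN$ be a parabolic subgroup.
\begin{enumerate}[\rm(a)]
\item Every $u\in U_k$ satisfies $|u|\leq2k|\lambda|$. Conversely, every $u\in U$ lies in $U_k$ for some $k=O(|u|)$.
\item If $v$ has level $n$, then $gv$ has level $n+|g|$, and $e_{U_k}v$ has level $n+2k|\lambda|$.
\item For $q\in Q$ and $y\in\B$, the image of $q$ in $\Lambda_L$ has length at most $d(y,qy)$.
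\item Suppose that $Q$ is proper, and that $\eta=\xi_Q$ satisfies $\angle(\xi,g\eta)\geq\angle(\xi,\eta)$ for all $g\in G_{x,n}$. Then $\eta\in u\cdot\partial\B(M)$ for some $u\in U$ with $|u|\leq2n|\lambda_Q|$.
\end{enumerate}
\end{proposition}

\begin{proof}
The first assertion of (a) is the triangle inequality. For the second, let $k\geq0$ be minimal such that $u$ fixes $y=x+k\lambda$, and suppose that $k>0$. By minimality the segments $[y,x]$ and $[y,ux]$ have different germs at $y$. These germs lie in a common apartment, where their directions are $W$-conjugates of $-\lambda$. The angle between them is therefore at least a constant $\theta_0$, and the CAT(0) inequality gives $|u|\geq2k|\lambda|\sin(\theta_0/2)$. Part (b) follows from (a) and \eqref{eq:MP}.

For (c), recall that $\B=U\cdot\B(M)$, and that there is a retraction $\rho_P:\B\to\B(M)$ with $\rho_P(uy)=y$ for $u\in U$ and $y\in\B(M)$. The ray from $uy$ to $\xi$ eventually coincides with $s\mapsto y+s\lambda$, and the distance between asymptotic rays is nonincreasing. So $\rho_P$ does not increase distances. It is equivariant for the map $P\to M$. Applying $\rho_Q$, and then projecting to the Euclidean factor of $\B(L)$, gives (c).

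To prove (d), choose an apartment containing the ray $[x,\eta)$, and put $y=x+n\lambda_Q$. Let $\zeta$ be the point opposite to $\eta$ in this apartment, and let $\overline N$ be the unipotent radical of the stabiliser of $\zeta$. By \eqref{eq:roots} we have $\overline N\cap G_y\subseteq G_{x,n}$.

There is an apartment that contains the germ of $[y,\eta)$ at $y$ and has $\xi$ in its boundary \cite[Theorem 11.63]{AB}. Extend the germ to a ray $[y,\eta')$ in that apartment. Then $\angle(\xi,\eta')=\angle_y(\xi,\eta)$. Both $(\zeta,y]\cup[y,\eta)$ and $(\zeta,y]\cup[y,\eta')$ are geodesic lines, so $\eta'$ is opposite to $\zeta$, and $\eta'=g\eta$ for some $g\in\overline N$. This $g$ fixes a subray of $(\zeta,y]$ pointwise. It therefore carries the first line onto the second and fixes $y$. Thus $g\in G_{x,n}$, and the hypothesis gives
\[
\angle_y(\xi,\eta)=\angle(\xi,g\eta)\geq\angle(\xi,\eta).
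\]

So the angle at $y$ equals $\angle(\xi,\eta)$. Hence the rays $[y,\xi)$ and $[y,\eta)$ coincide, form a line, or bound a flat sector \cite[II.9.9]{BH}. In each case they lie in an apartment \cite[Theorem 11.53]{AB}. An apartment with $\xi$ in its boundary is contained in $u\B(M)$ for some $u\in U$. Then $\eta\in u\cdot\partial\B(M)$ and $u^{-1}y=\rho_P(y)$, whence
\[
|u|\leq d(x,y)+d(y,ux)=d(x,y)+d(\rho_P(y),\rho_P(x))\leq2n|\lambda_Q|.\qedhere
\]
\end{proof}

Call a representation \emph{$C$-stable} if it satisfies Theorem \ref{thm:main}(a) with the constant $C$, for all $P$, $x$ and $n$. This property passes to subrepresentations and to direct sums. We shall prove that all representations are $C$-stable, for some constant $C$, by induction on the semisimple $F$-rank of $G$. In rank zero there are no proper parabolic subgroups and there is nothing to prove. We therefore assume the result for the proper Levi subgroups of $G$.

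The first half of the inductive step is a quantitative form of the geometric lemma of \cite{BZ,Casselman}.

\begin{proposition}\label{prop:induced}
There is a constant $C_1$ such that $\Ind_Q^GY$ is $C_1$-stable for every proper parabolic subgroup $Q$ and every smooth representation $Y$ of its Levi quotient.
\end{proposition}

\begin{proof}
Let $\Omega=G\xi_Q\cong G/Q$. We regard $X=\Ind_Q^GY$ as the space of smooth sections of an equivariant bundle on $\Omega$, with $(gf)(\eta)=g\cdot f(g^{-1}\eta)$. The stabiliser $Q_\eta$ acts on the fibre $Y_\eta$ through its Levi quotient. Put $\Omega_M=\Omega\cap\partial\B(M)$. Every $U$-orbit in $\Omega$ meets $\Omega_M$, by the Bruhat decomposition. It does so only once: $t$ fixes $\Omega_M$ pointwise, so if $\eta$ and $u\eta$ both lie in $\Omega_M$ then $u\eta=t^iut^{-i}\eta$, and this tends to $\eta$ as $i\to\infty$.

The function $\eta\mapsto\angle(\xi,\eta)$ on $\Omega$ is $U$-invariant and takes at most $|W|$ values. Let $\theta$ be one of them. Suppose that $f\in X$ has level $n$, dies in $X_U$, and vanishes at all points of angle less than $\theta$. We claim that for some $k=O(n)$ the section $e_{U_k}f$ vanishes at all points of angle at most $\theta$. This section again dies in $X_U$, and it has level $O(n)$ by Proposition \ref{prop:geometry}(b). The proposition thus follows by applying the claim at most $|W|$ times.

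To prove the claim, note that the support of $f$ is $G_{x,n}$-invariant. So Proposition \ref{prop:geometry}(d) applies to each point of angle $\theta$ in the support. By part (a) of that proposition there is a $j=O(n)$ such that all these points lie in $U_j\Omega_M$. Put $h=e_{U_j}f$.

Fix $\eta\in\Omega_M$ of angle $\theta$. On the orbit $U\eta$ the section $h$ is supported in $U_j\eta$. For $k\geq j$ and $u\in U_k$, the vector $u\cdot h(u^{-1}\eta)$ is therefore zero unless $u=su'$ with $s\in U_k\cap Q_\eta$ and $u'\in U_j$, in which case it equals $s\cdot h(\eta)$. Consequently
\begin{equation}\label{eq:fibre}
(e_{U_k}f)(\eta)=(e_{U_k}h)(\eta)=\gamma_k\,e_{U_k\cap Q_\eta}h(\eta)\qquad\text{for some }\gamma_k>0.
\end{equation}

Choose an apartment of $\B(M)$ containing $[x,\eta)$, and let $L$ be the corresponding Levi factor of $Q_\eta$. Then $P\cap L$ is a parabolic subgroup of $L$. Its unipotent radical $U'=U\cap L$ is the image of $U\cap Q_\eta$ in $L$. The left side of \eqref{eq:fibre} vanishes for large $k$, so $h(\eta)$ dies in $(Y_\eta)_{U'}$. Moreover $h(\eta)$ has level $O(n)$ for the group $L$ at the point $x$, because $h$ has level $O(n)$.

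By the inductive hypothesis, $e_Hh(\eta)=0$ for a compact subgroup $H\subseteq U'$ all of whose elements satisfy $|u|=O(n)$. (If $U'$ is trivial then $h(\eta)=0$ already.) Proposition \ref{prop:geometry}(a) gives a $k=O(n)$, independent of $\eta$, with $k\geq j$ and $H\subseteq U_k$. For this $k$, \eqref{eq:fibre} shows that $e_{U_k}f$ vanishes at $\eta$, and hence on $U_k\eta$. It vanishes on the rest of $U\eta$ because $f$ does. This proves the claim.
\end{proof}

We turn to the cuspidal representations. Fix $P$, $x$ and $n$, and consider the function
\[
f_k=(T^*)^kT^k=e_Ke_{U^{(k)}}e_K.
\]

\begin{lemma}\label{lem:projections}
Let $X$ be an admissible unitary representation. Then
\[
\tr(f_k\mid X)=\tr\big(e_{U^{(k)}}e_{K_V}\mid X^{K_M}\big)\geq0,
\]
with equality only if $e_{U_k}X^K=0$. Furthermore $f_k(1)=D^{-k}$, where $D=[U^{(1)}:K_U]$.
\end{lemma}

\begin{proof}
The operator $A=e_{U^{(k)}}e_{K_V}e_{K_M}=e_{U^{(k)}}e_K$ has finite rank. The last two factors are orthogonal projections, so $\tr A=\tr(A^*A)$; and $A^*A=f_k$. This trace is nonnegative, and it vanishes only if $A=0$, in which case $e_{U_k}e_K=0$. For the last assertion, $T^k$ is $D^{-k}$ times the characteristic function of $Kt^kK$, a set of volume $D^k$, and $f_k(1)$ is the square of its $L^2$-norm.
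\end{proof}

We shall study these traces through their generating functions. Say that a power series in $Z$ has \emph{degree at most $r$} if it is the expansion of a rational function that is bounded by a multiple of $|Z|^r$ as $Z\to\infty$. Such series form a vector space, and for polynomials this is the usual notion of degree.

\begin{lemma}\label{lem:series}
Let $\Lambda$ be a lattice in a Euclidean space, with unitary dual $\widehat\Lambda$, and let $b_1,\dots,b_l\in\Lambda$. There is a number $\kappa$, depending only on the vectors $b_i$, with the following property. Let $\nu\in\Lambda$, $\epsilon_i\in\{0,1\}$ and $c_i\in\C$, where $|c_i|<1$ whenever $\epsilon_i=0$. Then the power series
\[
\int_{\widehat\Lambda}\frac{\chi(\nu)\,d\chi}{\prod_{i=1}^l\big(1-c_iZ^{\epsilon_i}\chi(b_i)\big)}
\]
has degree at most $\kappa(1+|\nu|)$.
\end{lemma}

\begin{proof}
Put $y_i=c_iZ^{\epsilon_i}$, and write $Bm=\sum m_ib_i$ for $m\in\R^l$. For small $Z$ all $|y_i|$ are less than $1$, and the integral is the absolutely convergent sum of the monomials $y^m$ over the $m\in\N^l$ with $Bm=-\nu$. Choose a finite set $\mathcal R$ of nonzero elements of $\N^l\cap\ker B$ such that every nonzero element of $\N^l\cap\ker B$ has the same support as some element of $\mathcal R$. Multiply the sum by $\prod_{r\in\mathcal R}(1-y^r)$, which is a nonzero polynomial in $Z$. The coefficient of $y^m$ in the product, for $Bm=-\nu$, is
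\[
\sum(-1)^{|E|},\qquad\text{summed over the $E\subseteq\mathcal R$ with $\textstyle\sum_{r\in E}r\leq m$ coordinatewise.}
\]

Let $\rho$ be the sum of all coordinates of all elements of $\mathcal R$, and let $I=\{i\mid m_i\geq\rho\}$. If some $r\in\mathcal R$ is supported in $I$, then adding $r$ to $E$ or removing it does not affect the condition on $E$, and so the coefficient is zero. Otherwise $\ker B$, being a rational subspace, meets the cone $\R_{\geq0}^I$ only at $0$. By compactness, $\sum_{i\in I}m_i$ is then at most a fixed multiple of $|\sum_{i\in I}m_ib_i|$. The remaining coordinates of $m$ are less than $\rho$, and $Bm=-\nu$, so $\sum_im_i\leq\kappa(1+|\nu|)$ for a suitable $\kappa$. The product is thus a polynomial in $Z$ of at most this degree.
\end{proof}

We recall three standard facts. Let $Q=LN$ be a parabolic subgroup, conjugated so that $L$ and $M$ contain a common maximal split torus. Let $\sigma$ be an irreducible representation of $L$, and put $X_\chi=\Ind_Q^G(\sigma\chi)$.

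\begin{enumerate}[\rm(i)]
\item \emph{The geometric lemma} \cite[2.12]{BZ}, \cite[\S6.3]{Casselman}. The module $(X_\chi)_U$ has a filtration indexed by the double cosets $QwP$. The quotient indexed by $w\in W$ is induced from a conjugate of a Jacquet module of $\sigma\chi$, and that Jacquet module has length at most $|W|$. This quotient is therefore annihilated by a product of at most $|W|$ factors $t-c\,\chi(wtw^{-1})$, where the scalars $c\in\C^\times$ do not depend on $\chi$. The same holds with $V$ and $\overline P$ in place of $U$ and $P$.

\item \emph{The Plancherel formula} \cite[VIII.1]{Waldspurger}. For each $K$ there are finitely many pairs $(L,\sigma)$, with $\sigma$ in the discrete series of $L$, and numbers $\gamma(L,\sigma)>0$, such that every $K$-bi-invariant $f\in C_c^\infty(G)$ satisfies
\begin{equation}\label{eq:plancherel}
f(1)=\sum_{(L,\sigma)}\gamma(L,\sigma)\int_{\widehat{\Lambda_L}}\tr(f\mid X_\chi)\,\mu(\sigma\chi)\,d\chi.
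\end{equation}
Here $\mu=1$ if $L=G$. Every irreducible cuspidal representation of $G$ with a nonzero $K$-fixed vector has an unramified twist among the $\sigma$.

\item \emph{The shape of $\mu$.} The function $\mu(\sigma\chi)$ is a Laurent polynomial of radius $O(1)$, divided by $O(1)$ factors $1-c\,\chi(b)$ with $|c|<1$, $b\in\Lambda_L$ and $|b|=O(1)$.
\end{enumerate}

Let us explain how (iii) is read off from the literature. By \cite[V.2.1]{Waldspurger}, $\mu$ is a product of factors indexed by the reduced roots $\alpha$ of the split centre of $L$ in $N$. Each factor is a rational function, with no pole on the unit circle, of one variable $\chi(b_\alpha)$, where $b_\alpha$ is the primitive vector of $\Lambda_L$ in the direction of the coroot. For cuspidal $\sigma$, Silberger's formula \cite[Theorem 1.6]{Silberger81} (see also \cite[\S1]{Heiermann}) writes this factor as a quotient of polynomials of degree at most $4$ in $\chi(b_\alpha)^e$. The exponent $e$ is at most the index in $\Lambda_L$ of the image of the centre of $L$. For general $\sigma$ the factor is, up to a scalar, a product of $O(1)$ such factors attached to the cuspidal support of $\sigma$ \cite{Silberger80}, \cite[IV.3]{Waldspurger}. Finally, $\Lambda_L$ lies between the cocharacter lattice of the split centre of $L$ and the dual of the lattice of $F$-rational characters of $L$. So there are only $O(1)$ possibilities for it, and all of these bounds are constants.

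\begin{lemma}\label{lem:noncuspidal}
Let $(L,\sigma)$ occur in \eqref{eq:plancherel}, and suppose that $L\neq G$ or that $\sigma$ is not cuspidal. Then the series
\[
\sum_{k\geq0}Z^k\int_{\widehat{\Lambda_L}}\tr(f_k\mid X_\chi)\,\mu(\sigma\chi)\,d\chi
\]
has degree $O(n)$.
\end{lemma}

\begin{proof}
Each $X_\chi$ embeds in a properly induced representation, so it is $C_1$-stable by Proposition \ref{prop:induced}. With $k_1=\lceil(C_1+1)n\rceil$, the operator $T^{k_1}$ therefore kills the kernel of $X_\chi^K\to(X_\chi)_U$. Together with (i) this gives
\[
T^{k_1}\prod_{i=1}^l\big(T-c_i\chi(b_i)\big)=0\qquad\text{on }X_\chi^K.
\]
Here $l\leq|W|^2$, the $c_i\in\C^\times$ and $b_i\in\Lambda_L$ do not depend on $\chi$, and $|b_i|\leq|\lambda|$.

For unitary $\chi$, taking adjoints gives the corresponding identity for $T^*$. The $k_1$th power of the map $A\mapsto T^*AT$ on $\End(X_\chi^K)$ has image $(T^*)^{k_1}\End(X_\chi^K)T^{k_1}$. By the two identities, this image has a filtration with $l^2$ steps, on whose quotients the map acts by the scalars $c_i\overline{c_j}\chi(b_i-b_j)$. The sequence $\tr(f_k\mid X_\chi)$ thus satisfies the corresponding linear recurrence from $k=k_1$ onwards, and so
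\begin{equation}\label{eq:rational}
\sum_{k\geq0}\tr(f_k\mid X_\chi)Z^k=\frac{\Phi(\chi,Z)}{\prod_{i,j}\big(1-c_i\overline{c_j}Z\chi(b_i-b_j)\big)},
\end{equation}
where $\Phi$ is a polynomial in $Z$ of degree less than $k_1+l^2=O(n)$.

The function $f_k$ is supported on elements with $|g|\leq2k|\lambda|$. In the integral formula for the character of an induced representation, $\chi$ is evaluated only at elements of $Q$ that are conjugate to elements of this support. So Proposition \ref{prop:geometry}(c) shows that $\tr(f_k\mid X_\chi)$ is a Laurent polynomial of radius $2k|\lambda|$. Clearing the denominator in \eqref{eq:rational}, we find that $\Phi$ is a linear combination of terms $Z^k\chi(\nu)$ with $k=O(n)$ and $|\nu|=O(n)$.

Now multiply \eqref{eq:rational} by $\mu$, integrate over $\chi$ for small $Z$, and apply (iii) and Lemma \ref{lem:series} to each term. The list of vectors occurring in the denominator is one of $O(1)$ possible lists, so the number $\kappa$ is bounded by a constant.
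\end{proof}

\begin{proposition}\label{prop:cuspidal}
There is a constant $C_2$ such that every irreducible cuspidal representation of $G$ is $C_2$-stable.
\end{proposition}

\begin{proof}
Apply \eqref{eq:plancherel} to $f_k$, multiply by $Z^k$, and sum over $k$. By Lemma \ref{lem:projections} the left side becomes $(1-Z/D)^{-1}$, which has negative degree. The terms covered by Lemma \ref{lem:noncuspidal} have degree $O(n)$. Hence the sum of the remaining terms,
\[
\Psi(Z)=\sum_{k\geq0}Z^k\sum_{\sigma\text{ cuspidal}}\gamma(G,\sigma)\tr(f_k\mid\sigma),
\]
has degree $O(n)$ as well. (The integral over $\chi$ has disappeared, because unramified characters of $G$ are trivial on the support of $f_k$.)

Only finitely many $\sigma$ occur here. For each of them $\sigma^K$ is finite-dimensional and $\sigma_U=0$, so $T$ is nilpotent on $\sigma^K$. Thus $\Psi$ is a polynomial. Its degree is $O(n)$, so there is an integer $k=O(n)$ for which the coefficient of $Z^k$ is zero. By Lemma \ref{lem:projections} this coefficient is a sum of nonnegative terms, and their vanishing gives $e_{U_k}\sigma^K=0$ for each $\sigma$. This conclusion is unaffected by unramified twists.
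\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Bernstein's decomposition theorem \cite[VI.3 and VI.7]{Renard}, every smooth representation is a direct sum $X'\oplus X''$, where $X'$ is cuspidal and $X''$ embeds in a direct sum of properly induced representations. Proposition \ref{prop:induced} shows that $X''$ is $C_1$-stable. Let $G^1$ be the subgroup generated by the compact subgroups of $G$. The restriction of $X'$ to $G^1$ is a direct sum of irreducible representations, each of which occurs in an irreducible cuspidal representation of $G$ \cite[VI.3]{Renard}. Since $K$ and $U$ lie in $G^1$, Proposition \ref{prop:cuspidal} shows that $X'$ is $C_2$-stable. This completes the induction, and Lemma \ref{lem:complex} gives the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:support}]
We may assume that $G$ has positive semisimple rank, since otherwise $\overline d=0$. Put $K=G_{x,n}$ and $y=g^{-1}x$, so that $e_Kge_K=g\,e_{G_{y,n}}e_K$. Choose an apartment containing $x$ and $y$, and a system of simple roots for which $y-x$ is dominant. Let $\alpha$ be a simple root for which $s=\alpha(y-x)$ is largest. Then $\overline d(x,gx)=O(s)$.

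Let $P=MU$ be the standard maximal parabolic subgroup for which $\alpha$ is a root of $U$. Every root $a$ of $U$ satisfies $a(y-x)\geq s$. By Theorem \ref{thm:main}(a) there is a $k=O(n)$ such that $e_{U_k}e_K$ is zero on all cuspidal modules. If $s\geq n+k|\lambda|$, then $U_k\subseteq G_{y,n}$ by \eqref{eq:roots}, and so $e_{G_{y,n}}e_K=e_{G_{y,n}}e_{U_k}e_K$ is zero on these modules too.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:degree}]
We follow the proof of rationality in \cite[IV.1]{Waldspurger}, using Theorem \ref{thm:main} to keep track of degrees. It is enough to consider $\chi$ in the domain of convergence. Let $X_\chi=\Ind_P^G(\sigma\chi)$, and put $\phi(f)=J_\chi f(1)$. The map $\phi$ factors through $(X_\chi)_V$, and $\phi(tf)=c_0\chi(t)\phi(f)$ for a scalar $c_0\neq0$ that does not depend on $\chi$. Let $X_\chi^\circ$ be the subspace of functions supported in the open cell $PV$. Then $\phi$ identifies $(X_\chi^\circ)_V$ with the space of $\sigma$.

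By (i), the quotient $(X_\chi)_V/(X_\chi^\circ)_V$ is annihilated by a product $\prod_{i=1}^l\big(t-c_i\chi(w_itw_i^{-1})\big)$, where $l\leq|W|^2$ and no $w_i$ lies in the Weyl group of $M$. Thus $w_i\lambda\neq\lambda$. Since $|w_i\lambda|=|\lambda|$, no orthogonal projection of $w_i\lambda$ can equal $\lambda$, and so $w_itw_i^{-1}$ and $t$ have different images in $\Lambda_M$. Therefore
\[
\beta(\chi)=\prod_{i=1}^l\big(c_0\chi(t)-c_i\chi(w_itw_i^{-1})\big)
\]
is a nonzero Laurent polynomial of radius $O(1)$.

Let $f$ have level $n$, with restriction to $G_x$ independent of $\chi$, and put $f'=\prod_i\big(t-c_i\chi(w_itw_i^{-1})\big)f$. Then $f'$ has level $n'=n+l|\lambda|$. Its image in $(X_\chi)_V$ lies in $(X_\chi^\circ)_V$ and is fixed by $M_{x,n'}$. So it is also the image of a function $f''$ of level $n'$ supported on $PG_{x,n'}=P(V\cap G_{x,n'})$. Theorem \ref{thm:main}(a), applied to $\overline P$, gives $e_{V_k}(f'-f'')=0$ for $k=Cn'$. Evaluating at the identity, we obtain
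\[
\beta(\chi)J_\chi f(1)=\phi(f')=\phi(f'')=\int_{V_k}f''(\bar u)\,d\bar u=\int_{V_k}f'(\bar u)\,d\bar u.
\]

The last integral involves the values of $f$ only at the elements $g=\bar ut^i$ with $\bar u\in V_k$ and $0\leq i\leq l$, and these satisfy $|g|=O(n)$. If we write $g=qg_0$ with $q\in P$ and $g_0\in G_x$, then $|q|=|g|$, and $f(g)$ depends on $\chi$ only through the factor $\chi(q)$. By Proposition \ref{prop:geometry}(c) the integral is a Laurent polynomial of radius $O(n)$. Replacing $f$ by its translates under $G_x$, which again have level $n$, gives the same conclusion for $\beta(\chi)J_\chi f$ at every point of $G_x$.
\end{proof}

\end{document}
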